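# Unconditional and smooth regularity of Brakke flows near triple junctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an integral Brakke flow weakly close to a static multiplicity-one triple junction is a $C^{1+\alpha}$ deformation of it. The flow may have any dimension and codimension, and may be forced. This removes the slicing hypothesis (A6) from a theorem of Stuvard and Tonegawa. We also prove $C^{2+\beta}$ regularity up to the junction when the forcing is $C^\beta$, and smoothness when the forcing is smooth. The same method gives $\varepsilon$-regularity at tetrahedral points of multiphase flows.

## 1. Introduction

### 1.1 Setting

Fix $1\le k<n$, $E_1\ge1$, $p\in[2,\infty)$ and $q\in(2,\infty)$ with
$$\alpha:=1-k/p-2/q>0 .$$
Open and closed balls are denoted by $U_r$ and $B_r$. For $z=(X,t)\in\mathbb R^n\times\mathbb R$ put $|z|=\max\{|X|,|t|^{1/2}\}$, $P_r(z)=U_r(X)\times(t-r^2,t]$ and $P_r=P_r(0)$. The spaces $C^{l+\beta}$ are the parabolic Hölder spaces. In particular, $[f]_{1+\alpha}$ controls the $\alpha$-Hölder seminorm of $\nabla f$ and the $\frac{1+\alpha}2$-Hölder seminorm of $f$ in time.

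A *flow* $\mathcal V$ is a family of $k$-varifolds $V_t$, with weights $\mu_t$, together with a vector field $u$, satisfying conditions (A1)–(A5) of [ST1]:

* (A1) For a.e. $t$, $V_t$ is integral and has generalized mean curvature $h$, and $\iint|h|^2d\mu_tdt<\infty$.
* (A2) $\mu_t(B_r(X))\le E_1\omega_kr^k$ for all balls in the domain.
* (A3) $\|u\|:=\big(\int(\int|u|^pd\mu_t)^{q/p}dt\big)^{1/q}<\infty$.
* (A4) For $t_1<t_2$ and all $C^1$ functions $\phi\ge0$ with compact spatial support,
$$\int\phi\,d\mu_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\phi_t+(\nabla\phi-\phi h)\cdot(h+u^\perp)\big)\,d\mu_t\,dt .$$
* (A5) $t\mapsto\mu_t$ is left-continuous. This is only a normalization.

We write $\mathcal V^{z,r}$ for the parabolic rescaling that takes $P_r(z)$ to $P_1$. Its forcing has norm at most $r^\alpha\|u\|$. The excess over a set $\mathbf K\subset\mathbb R^n$ is
$$E(z,r,\mathbf K)=\Big(r^{-k-4}\iint_{P_r(z)}\operatorname{dist}^2(\cdot,\mathbf K)\,d\mu_t\,dt\Big)^{1/2}.$$

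Let $S$ be a $(k-1)$-dimensional subspace, and write $X=x+y$ with $x\in S^\perp$, $y\in S$. Let $w_1,w_2,w_3\in S^\perp$ be unit vectors with sum zero. The triple junction is
$$\mathbf Y=\{y+sw_i:\ y\in S,\ s\ge0,\ i=1,2,3\}.$$
The plane $\mathbf L_i=\mathbb Rw_i\oplus S$ has coordinates $(s,y)$, and $\pi_i,\pi_i^\perp$ are the projections onto $\mathbf L_i,\mathbf L_i^\perp$. The analogues of $P_r$ in the variables $(s,y,t)$ and $(y,t)$ are $Q_r$ and $Q'_r$.

### 1.2 Known results

Simon [S1] proved $\varepsilon$-regularity near $\mathbf Y$ for stationary varifolds. For Brakke flows, Tonegawa and Wickramasekera [TW] treated curves in the plane. Schulze and White [SW] treated flows that are assumed smooth near their triple junction points, and weak limits of such flows. Krummel [Kr] showed that $C^{2+\beta}$ regularity up to the junction implies smoothness.

The best result known to us for general flows is due to Stuvard and Tonegawa [ST1, Theorem 2.7]. It is Theorem A below under an additional hypothesis, (A6). That hypothesis imposes, at every scale, lower bounds for the length and second moment of almost every slice orthogonal to $S$. They verify it for multiphase flows and for flows of currents mod 3. In [ST1, Section 9] they ask three questions:

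1. Can (A6) be removed?
2. Is the flow $C^{2+\beta}$, or smooth, up to the junction? This was open even for $u=0$.
3. Is there an analogous theorem near tetrahedral cones, for flows with a cluster structure?

The stationary tetrahedral theory is due to Taylor [Ta] and Colombo–Edelen–Spolaor [CES]; see also [D] and [CL]. Fang and Han [FH] study uniqueness of static tangent flows that are smooth minimal cones or cylinders over them.

### 1.3 New results

We answer all three questions affirmatively.

**Theorem A.** *For $\nu\in(0,1]$ there are $\varepsilon,C>0$, depending only on $n,k,p,q,E_1,\nu$, with the following property. Let $\mathcal V$ be a flow in $P_1$, put $\mathcal E=E(0,1,\mathbf Y)$, and suppose that*
$$\mathcal E+\|u\|<\varepsilon,\qquad \mu_{-9/10}(B_{1/2})\le(3-\nu)\omega_k2^{-k},\qquad \operatorname{spt}\mu_0\cap B_{1/24}(w_i/2)\ne\emptyset\quad(i=1,2,3).\tag{1.1}$$
*Then there are functions $\xi:Q'_{3/4}\to S^\perp$ and $f_i:\Omega_i\to\mathbf L_i^\perp$, where $\Omega_i=Q_{3/4}\cap\{s\ge\xi(y,t)\cdot w_i\}$, such that in $P_{3/4}$ the measure $\mu_t$ is $\mathcal H^k$ restricted to the union of the graphs of the $f_i(\cdot,t)$. These graphs meet exactly along the graph of $\xi(\cdot,t)$, at $120^\circ$, and*
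$$\|\xi\|_{C^{1+\alpha}}+\sum_i\|f_i\|_{C^{1+\alpha}(\Omega_i)}\le C(\mathcal E+\|u\|).$$

**Theorem B.** *Let $\beta\in(0,1)$ and $u\in C^\beta(P_1;\mathbb R^n)$. Assume (1.1) with $\|u\|_{C^\beta}$ in place of $\|u\|$, for a suitable $\varepsilon=\varepsilon(n,k,\beta,E_1,\nu)$. Then*
$$\|\xi\|_{C^{2+\beta}}+\sum_i\|f_i\|_{C^{2+\beta}(\Omega_i)}\le C(\mathcal E+\|u\|_{C^\beta}).$$
*If $u$ is also smooth, then $\xi$ is smooth and each $f_i$ is smooth up to the junction. If $u=0$, their derivatives of order $l$ are bounded by $C_l\,\mathcal E$.*

**Corollary.** *Let $\mathcal V$ be any unforced integral Brakke flow in an open subset of space-time. Let $\mathcal R$ be the set of points where some tangent flow is a static multiplicity-one triple junction. Near each point of $\mathcal R$, the flow is a smooth mean curvature flow with a triple edge. In particular, $\mathcal R$ is a smooth $k$-dimensional submanifold of space-time.*

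*If no static tangent flow invariant under a $(k-1)$-dimensional subspace has density $\ge2$, then the rest of the singular set has parabolic Hausdorff dimension at most $k$.*

Here and below, "static" means independent of $t\in\mathbb R$. The Corollary was known, with $C^{1+\alpha}$ regularity, for multiphase and mod 3 flows [ST1, Theorem 1.3].

For the third question let $n=k+1\ge3$. Let $\mathbf T$ be the product of $S=\mathbb R^{k-2}$ with the cone over the edges of a regular tetrahedron. Put $\ell=\arccos(-1/3)$, so that $\mathbf T$ has density $3\ell/\pi<2$.

Call a flow *multiphase* if for a.e. $t$ there is a finite partition into sets $\mathcal O_a(t)$ of finite perimeter such that $2\mu_t=\sum_a\mathcal H^k\llcorner\partial^*\mathcal O_a(t)$ in every cylinder where the flow has unit density. This includes the cluster-like flows of [ST1, Definition 8.1], and hence the flows constructed in [ST3].

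For a flow in $P_2$, and rotations $\mathbf K,\mathbf K'$ of a given cone, put
$$D(\mathcal V,\mathbf K)=\|u\|+\sup_{-4<t\le0}\,\sup_{\phi}\Big|\int\phi\,d\mu_t-\int_{\mathbf K}\phi\,d\mathcal H^k\Big|,\qquad \mathsf d(\mathbf K,\mathbf K')=\min_{O\in \mathrm O(n),\ O\mathbf K=\mathbf K'}|O-I| ,$$
where $\phi$ ranges over the 1-Lipschitz functions in $C_c(U_2)$.

**Theorem C.** *Assume $\alpha<\pi/\ell-1=0.644\ldots$, which can always be arranged by lowering $q$. There are $\varepsilon,C>0$, depending only on $k,p,q,E_1$, with the following property. Let $\mathcal V$ be a multiphase flow in $P_2$ with $D(\mathcal V,\mathbf T)<\varepsilon$, and put $\Lambda=E(0,1,\mathbf T)+\|u\|$. Then in $P_{3/4}$:*

1. *The set of points of Gaussian density at least $3\ell/\pi$ is the graph of a map $\xi:Q'_{3/4}\to S^\perp$ with $\|\xi\|_{C^{1+\alpha}}\le C\Lambda$.*
2. *At each such point $z=(X,t)$, the tangent flow is unique for negative times and is a rotation $\mathbf K_z$ of $\mathbf T$. Moreover $E(z,r,X+\mathbf K_z)\le C\Lambda r^\alpha$ for $r\le10^{-4}$, and $\mathsf d(\mathbf K_z,\mathbf K_{z'})\le C\Lambda|z-z'|^\alpha$.*
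3. *Every other point of the support has a backward neighbourhood in which the flow is a $C^{1+\alpha}$ graph or a triple junction as in Theorem A.*

### 1.4 Method

The proof in [ST1] adapts Simon's non-concentration estimates, and this is where (A6) enters. We do not use those estimates. We first show that the flow is close to a triple junction at *every* scale around *every* point of density at least $3/2$. We then blow up where a weighted excess is almost maximal. The blow-up is controlled at all smaller scales, so its excess cannot concentrate.

Several ingredients come from earlier work.

* The no-hole argument, the test field $x$ and the reflection argument are from [S1], [TW] and [ST1].
* Rigidity of blow-ups with Gaussian ratios at most $3/2$ is used in [SW].
* Proving closeness at all scales first is in the spirit of [D] and [NV].
* The choice of a nearly maximal point and scale follows [S2].
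* Section 6 uses a variant of the hodograph transform of [KNS] and [Kr], and the dyadic approximation of [Wa].

## 2. Standard facts

Constants depend on $n,k,p,q,E_1$ unless we say otherwise. We pass to subsequences without comment. We use Brakke's theorem [B] that $h$ is normal to an integral varifold, and the following five facts.

**(F1) Monotonicity** ([KT, Proposition 6.2]). Let $\rho_z$ be the $k$-dimensional backward heat kernel with pole $z=(X,t)$, and let $\eta$ be a spatial cut-off equal to $1$ on $B_\varrho(X)$. For $t_1<t_2<t$,
$$\int\eta\rho_z\,d\mu_{t'}\Big|_{t'=t_1}^{t_2}\le C\|u\|^2(t_2-t_1)^\alpha+C_{\eta,\varrho}(t_2-t_1).$$
The Gaussian density $\Theta$ therefore exists. It is upper semicontinuous and is at least $1$ on the space-time support.

**(F2) Compactness** ([I, §7], [To, Chapter 3]). If $\|u_j\|\to0$, a subsequence of the $\mu^j_t$ converges, for every $t$, to an unforced integral Brakke flow. By (F1), $z_j\to z$ implies $\limsup\Theta_j(z_j)\le\Theta(z)$.

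**(F3) Cone splitting** ([Wh, §8]). Let $\mathcal W$ be an unforced integral Brakke flow in $\mathbb R^n\times(-\infty,0]$. Suppose that all Gaussian ratios $\int\rho_z\,d\mu_{t'}$ are at most $\theta=\Theta(0)$, and that $\Theta(X,t)\ge\theta$. Then for negative times $\mathcal W$ is self-similar and invariant under translation along $\mathbb RX$. If $t<0$, it equals a fixed stationary cone at all negative times.

**(F4) Stratification** ([Wh, §§8–9]). Let $m\in\{k-1,k-2\}$. Outside a set of parabolic Hausdorff dimension at most $m+1$, every point of the support before the end time has a tangent flow of one of two kinds:

* a plane with integer multiplicity, for negative times;
* a static cone invariant under an $m$-dimensional subspace.

White's theorem is an abstract statement about upper semicontinuous functions. By (F1) and (F2) it applies to forced flows, as in [TW] and [ST1].

**(F5) End-time regularity near a plane** ([ST2, Theorems 2.2 and 2.3]). Let $\mathcal V^j$ be flows in $P_2$ with $\|u_j\|\to0$ and $\mu^j_t\to\mathcal H^k\llcorner\mathbf L$ for $t<0$, where $\mathbf L$ is a $k$-plane through $0$. Suppose that their space-time supports meet $U_{1/10}\times\{0\}$. Then for large $j$ the flow in $P_{1/5}$ is a multiplicity-one graph over $\mathbf L$, with $C^{1+\alpha}$ norm at most $C(E(0,1,\mathbf L)+\|u_j\|)$. The time $t=0$ is included because of (A5). If the forcing is $C^\beta$, such a graph is locally $C^{2+\beta}$ and moves classically with normal velocity $h+u^\perp$.

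## 3. Closeness at all scales

In Sections 3 and 4, $\mathbf C$ is either $\mathbf Y$ or $\mathbf T$. It has spine $S$, of dimension $m$, and density $\theta$. Its *faces* are its open $k$-dimensional faces. We put $\Sigma=\{\Theta\ge\theta\}$, with time slices $\Sigma_t$. When $\mathbf C=\mathbf T$, the given flows are multiphase.

Only four statements depend on the choice of cone: (3.1) and Lemmas 1, 2 and 6. We prove them first for $\mathbf Y$. Section 7 proves them for $\mathbf T$, using Theorem A.

> **(3.1)** Consider a nonzero stationary integral cone invariant under an $m$-dimensional subspace. If its density is $\theta$, it is a rotation of $\mathbf C$. If its density is less than $\theta$, it is a multiplicity-one plane or, when $\mathbf C=\mathbf T$, a triple junction.

For $\mathbf Y$ this is clear, since the cross-section consists of two or three rays whose directions sum to zero.

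We write **$\mathcal V^j\to\mathbf C$ in $P_R$** if:

* $\|u_j\|\to0$;
* $\mu^j_t\to\mathcal H^k\llcorner\mathbf C$ in $U_R$ for every $t\in(-R^2,0)$;
* each face contains, inside $U_R$, a limit of points of $\operatorname{spt}\mu^j_0$.

A flow is a *perturbation of $\mathbf C$ of size $\epsilon$* on a set away from $S$ if that set is covered by a fixed finite family of cylinders, in each of which the flow is zero or a multiplicity-one graph over a face, with $C^{1+\alpha}$ norm at most $\epsilon$. For $\mathbf T$ we also allow cylinders in which it is a triple junction as in Theorem A, with norms at most $\epsilon$.

**Lemma 1.** *Let $\mathcal V^j\to\mathbf C$ in $P_R$, let $R'<R''<R$, and let $\sigma>0$. For large $j$, the flow $\mathcal V^j$ is a perturbation of $\mathbf C$ on $P_{R'}\cap\{|x|\ge\sigma\}$, of size*
$$C_{\sigma,R',R''}\big(E(0,R'',\mathbf C)+\|u_j\|\big)\to0 .$$
*Moreover $\mu_t^j\to\mathcal H^k\llcorner\mathbf C$ in $U_{R'}$, uniformly for $-R'^2<t\le0$.*

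*Proof for $\mathbf Y$.* By (F2), the supports eventually avoid each compact set disjoint from $\mathbf C\times\mathbb R$. Apply (F5) in small cylinders centred on the faces. At negative end times, its non-vanishing hypothesis follows from the convergence. At time $0$ it holds near one point of each face, and the conclusion of (F5) passes it along any finite chain of small balls in that face.

The last assertion follows because $\mu^j_t(U_{R'}\cap\{|x|<\sigma\})\le C\sigma$ by (A2). ∎

**Lemma 2 (no holes).** *In the same situation, for large $j$ we have $\Sigma_j\cap P_{R'}\subset\{|x|<\sigma\}$. Moreover, for every $(y,t)\in Q'_{R'}$ there is $x$ with $|x|<\sigma$ and $(x+y,t)\in\Sigma_j$.*

*Proof for $\mathbf Y$.* The first assertion follows from (F2). We may take $\sigma$ small and use that assertion and Lemma 1 with a slightly larger radius. Fix a large $j$.

Suppose the second assertion fails. Since $\Sigma_j$ is closed, $\Theta<\theta$ on $\{|x|\le\sigma\}\times G$ for some nonempty open set $G\subset S\times(-\infty,0)$. The space $S\times\mathbb R$ has parabolic dimension $m+2$, so the exceptional set of (F4) projects to a null set in it. Choose $(y_1,t_1)\in G$ outside this null set.

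By (3.1) and (F5), every point of the support in $\{|x|\le\sigma\}$ over $(y_1,t_1)$ is regular. By compactness there is a ball $B\subset S$ about $y_1$ such that
$$M=\operatorname{spt}\mu^j_{t_1}\cap\{|x|\le\sigma,\ y\in B\}$$
is a $C^1$ manifold of dimension $m+1$ with boundary. The projection $M\to B$ is proper, so its restriction to $\partial M$ has degree $0$ mod $2$. But by Lemma 1, $\partial M$ consists of three graphs over $B$. This is a contradiction. ∎

If $D(\mathcal V^j,\mathbf C)\to0$, then $\mathcal V^j\to\mathbf C$ in $P_2$. Hence Lemmas 1 and 2, with $R=2$, apply to every flow for which $D(\mathcal V,\mathbf C)$ is small enough. Put
$$D(z,r)=\min_{O\in \mathrm O(n)}D(\mathcal V^{z,r},O\mathbf C),\qquad r_0=1/100 .$$

**Proposition 3.** *If $\mathcal V^j\to\mathbf C$ in $P_{0.94}$, then*
$$\sup\{D_j(z,r):\ z\in\Sigma_j\cap P_{0.9},\ 0<r\le r_0\}\to0 .$$

*Proof.* By Lemmas 1 and 2, this holds if $r$ is bounded below. Suppose the proposition fails. By repeatedly doubling a bad radius, we find a fixed $\delta>0$, as small as we like, points $z_j\in\Sigma_j\cap P_{0.9}$ and radii $r_j\to0$ with
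$$D_j(z_j,r_j)\le\delta<D_j(z_j,r_j/2).$$
Let $z_j\to(X_*,t_*)$. Let $\mathcal W^j$ be $(\mathcal V^j)^{z_j,r_j}$, rotated so that $D(\mathcal W^j,\mathbf C)\le\delta$. By (F2), $\mathcal W^j$ converges to an unforced flow $\mathcal W$ in $\mathbb R^n\times(-\infty,0]$.

*All Gaussian ratios of $\mathcal W$ are at most $\theta$.* Such a ratio is at most $\liminf\int\eta\rho_{z'_j}\,d\mu^j_{t''_j}$ for some $z_j'\to(X_*,t_*)$ and $t_j''\to t_*$. Here $\eta\in C_c^\infty(U_{0.94};[0,1])$ equals $1$ on $B_{0.92}$. By (F1), for small $\varsigma>0$ this is at most
$$\lim_j\int\eta\rho_{z_j'}\,d\mu^j_{t_*-\varsigma}+C\varsigma\le\theta+C\varsigma ,$$
because the Gaussian ratios of $\mathbf C$ are at most $\theta$. Now let $\varsigma\to0$.

*$\mathcal W$ is a rotation of $\mathbf C$.* By (F2), $\mathcal W$ has density $\theta$ at the origin. Let $e_1,\dots,e_m$ be an orthonormal basis of $S$. Since $\delta$ is small, Lemma 2 gives points of $\mathcal W^j$ of density at least $\theta$ lying over $(y,t)=(0,-1/4)$ and over each $(e_l/2,0)$. Their limits have density at least $\theta$ in $\mathcal W$. By (F3), for $t<0$ the flow $\mathcal W$ is a fixed stationary cone, invariant along $m$ independent directions. By (3.1), it is a rotation $\mathbf K$ of $\mathbf C$.

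Since $\delta$ is small, $\mathbf K$ is close to $\mathbf C$. For the same reason, the support of $\mathcal W^j$ at time $0$ passes close to a fixed point of each face of $\mathbf C$. Limits of these support points have positive density, so they lie on $\mathbf K$, one on each face. Thus $\mathcal W^j\to\mathbf K$ in $P_2$. Lemma 1 now gives $D_j(z_j,r_j/2)\to0$, a contradiction. ∎

A *copy* of $\mathbf C$ is its image under a rigid motion. Define
$$e(z,r)=\inf_{\text{copies }\mathbf K}E(z,r,\mathbf K),\qquad \bar e(z,r)=\sup_{0<r'\le r}e(z,r')+r^\alpha\|u\| .$$
Call $(z,r)$ *$\delta$-good* if $z\in\Sigma$ and $D(z,r')\le\delta$ for all $r'\le r$.

**Lemma 4.** *For small $\delta$, each $\delta$-good pair $(z,r)$, with $z=(X,t)$, has a rotation $\mathbf K_{z,r}$ of $\mathbf C$, with spine $S_{z,r}$, such that:*

* (a) *$E(z,r,X+\mathbf K_{z,r})\le C\bar e(z,r)$.*
* (b) *$\mathcal V^{z,r}$ is a perturbation of $\mathbf K_{z,r}$ of size $C\bar e(z,r)$ on $P_{3/4}\cap\{\operatorname{dist}(\cdot,S_{z,r})\ge1/100\}$.*
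* (c) *For the flow $\mathcal V^{z,r}$ and $-1<t'\le0$, each of the sets $\Sigma_{t'}$ and $S_{z,r}$ lies, inside $U_1$, within distance $o(1)$ of the other as $\delta\to0$.*
* (d) *If $E':=E(z,r,X_0+O\mathbf C)$ is small, then*
$$\mathsf d(O\mathbf C,\mathbf K_{z,r})+r^{-1}\operatorname{dist}(X-X_0,OS)\le C\big(E'+\bar e(z,r)\big).$$

*Proof.* We first prove the following claim.

(∗) *Suppose $D(\mathcal V,\mathbf C)$ is small, and two copies $\mathbf K',\mathbf K''$ have small excesses $E',E''$ in $P_1$. Then both are close to $\mathbf C$, and $\mathbf K''=g\mathbf K'$ for a rigid motion $g$ with $|g-\mathrm{id}|\le C(E'+E'')$ on $U_2$.*

Closeness follows by compactness, since a limit of copies that contains $\mathbf C\cap U_1$ must be $\mathbf C$. Now fix a small disc in each face of $\mathbf C$. Over it, the flow is a graph by Lemma 1, and $\mathbf K',\mathbf K''$ are graphs of affine functions. By the triangle inequality in $L^2$, these affine functions differ by at most $C(E'+E'')$.

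Consider the map sending a rigid motion $g$ to the tuple of affine planes spanned by the faces of $g\mathbf C$. It is an orbit map, so it has constant rank. The motions near the identity that fix this tuple are exactly those that fix $\mathbf C$. The map is therefore bi-Lipschitz on a small slice transversal to the stabilizer, and this slice parametrizes the copies near $\mathbf C$. This proves (∗).

Consequently $e(z,r)$ is attained by a copy $\tilde{\mathbf K}_{z,r}$ whose spine meets $U_r(X)$. Let $\mathbf K_{z,r}$ be its translate with spine through $0$. Apply (∗) in $P_{r'/2}(z)$ to $\tilde{\mathbf K}_{z,r'}$ and $\tilde{\mathbf K}_{z,r'/2}$. The distances from $X$ to their spines differ by at most $Cr'e(z,r')$. Summing over $r'=2^{-l}r$ shows that $X$ is within $Cr\bar e(z,r)$ of the spine of $\tilde{\mathbf K}_{z,r}$.

This gives (a), and together with (∗) it gives (d). Finally, $D(\mathcal V^{z,r},\mathbf K_{z,r})\to0$ as $\delta\to0$, so (b) and (c) follow from (a) and Lemmas 1 and 2. ∎

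Suppose that $(z,r)$ and $(z',r')$ are $\delta$-good, $P_{r'}(z')\subset P_r(z)$ and $r'\ge r/2$. Then (a), and (d) applied at $(z',r')$, give
$$\mathsf d(\mathbf K_{z,r},\mathbf K_{z',r'})+r^{-1}\operatorname{dist}(X'-X,S_{z,r})\le C\big(\bar e(z,r)+\bar e(z',r')\big).\tag{3.2}$$

## 4. Decay of the excess

Put $\kappa=(k+4)/2$ and $c_0=2^{-\kappa-3}$.

**Proposition 5.** *There is $N\ge1$ with the following property. Let $\mathcal V$ be a flow in $P_{4N}$ with $0\in\Sigma$, and let $\epsilon>0$. Suppose that $\|u\|\le\epsilon/N$, and that for all $z\in\Sigma\cap P_N$ and $0<r\le N$,*
$$D(z,r)\le1/N,\qquad e(z,r)\le\epsilon(1+r)^\alpha .$$
*Then $e(0,1)\le c_0\epsilon$.*

*Proof.* Otherwise there are counterexamples $\mathcal V^j,\epsilon_j$ with $N=j$. We usually omit the index $j$ and always take $j$ large. Since $D(0,1)\to0$, we have $c_0\epsilon<e(0,1)\to0$. Also $\|u\|=o(\epsilon)$ and $\bar e(z,r)\le2\epsilon(1+r)^\alpha$. Rotate so that $\mathbf K_{0,1}=\mathbf C$.

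*Step 1: height bound.* Fix $R\ge1$. Let $z'=(X',t)\in\Sigma\cap P_{4R}$, with $X'=x'+y'$, and let $r\le8R$. Apply (3.2) along dyadic radii from $(0,1)$ up to $(0,16R)$, then pass to $(z',8R)$, and descend to $(z',r)$. This gives
$$|x'|\le C\epsilon R^{1+\alpha},\qquad \mathsf d(\mathbf K_{z',r},\mathbf C)\le C\epsilon\,(R^\alpha+|\log r|).\tag{4.1}$$
In particular $\mathcal V^j\to\mathbf C$ in every $P_R$.

Let $(X,t)\in P_R$ with $X\in\operatorname{spt}\mu_t\setminus\Sigma_t$. Let $X'$ be a nearest point of $\Sigma_t$, and put $d=|X-X'|$. Lemma 2 gives $d\le2R$. By Lemma 4(c), $\operatorname{dist}(X-X',S_{z',4d})\ge d/2$, since otherwise $\Sigma_t$ would have a point nearer to $X$. So $X$ lies in the region where Lemma 4(b) applies at $(z',4d)$. Together with (4.1), this gives
$$\operatorname{dist}(X,\mathbf C)\le C\epsilon R^{1+\alpha}\quad\text{on the whole support in }P_R .\tag{4.2}$$

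*Step 2: the blow-up.* Over compact subsets of the faces, the flow is the graph of a function $f$ with $C^{1+\alpha}$ norm $O(\epsilon)$, by Lemma 1 and (4.2). Hence $f/\epsilon\to v$ locally uniformly up to $t=0$, together with the spatial gradients, and
$$|v(z)|\le C(1+|z|)^{1+\alpha}.\tag{4.3}$$

The function $v$ is caloric on each face. To see this, let $\psi\ge0$ be a test function on that face times $(-\infty,0)$, extended to be constant in the normal directions. Let $\mathbf a$ be a unit normal to the face. Use (A4) with $\phi=(1+\mathbf a\cdot X)\psi$, cut off away from the support. If $T$ denotes the projection onto the tangent plane, we obtain
$$0\le\iint(\phi_t-T:\nabla^2\phi)\,d\mu_t\,dt+o(\epsilon).$$
On the graph the area element is $1+O(\epsilon^2)$, and
$$T:\nabla^2\phi=(1+\mathbf a\cdot f)\Delta\psi+2\nabla(\mathbf a\cdot f)\cdot\nabla\psi+O(\epsilon^2).$$
Therefore $0\le\iint(\mathbf a\cdot v)(\psi_t+\Delta\psi)$. Replacing $\mathbf a$ by $-\mathbf a$ gives equality.

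The next lemma is proved in Section 5 for $\mathbf Y$ and in Section 7 for $\mathbf T$.

**Lemma 6.** *$v$ is the normal part of a time-independent Killing field $\Xi$ of $\mathbb R^n$.*

*Step 3: conclusion.* Put $\mathbf K_j=\exp(\epsilon\Xi)\mathbf C$ and fix $\sigma>0$. On the support in $P_1$, outside the $\sigma$-neighbourhood of the singular set of $\mathbf C$, we have $\operatorname{dist}(\cdot,\mathbf K_j)=o(\epsilon)$ uniformly. Inside that neighbourhood the distance is at most $C\epsilon$ by (4.2), and the measure is at most $C\sigma$ by (A2). Hence
$$\limsup\epsilon^{-2}e(0,1)^2\le C\sigma .$$
For small $\sigma$ this contradicts $e(0,1)>c_0\epsilon$. ∎

**Proposition 7.** *Let $\mathcal V^j$ be flows in $P_1$ with $\mathcal V^j\to\mathbf C$ in $P_{0.94}$, and suppose $\Lambda:=E(0,1,\mathbf C)+\|u_j\|\to0$. Put $r_1=10^{-4}$. For large $j$, each $z=(X,t)\in\Sigma\cap P_{0.88}$ has a rotation $\mathbf K_z$ of $\mathbf C$, with spine $S_z$, such that for $r\le r_1$ and $z'\in\Sigma\cap P_{0.88}$,*
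$$\mathsf d(\mathbf K_z,\mathbf C)\le C\Lambda,\qquad E(z,r,X+\mathbf K_z)\le C\Lambda r^\alpha,\qquad\mathsf d(\mathbf K_z,\mathbf K_{z'})\le C\Lambda|z-z'|^\alpha.\tag{4.4}$$
*The flow $\mathcal V^{z,r}$ is a perturbation of $\mathbf K_z$ of size $C\Lambda r^\alpha$ on $P_{3/4}\cap\{\operatorname{dist}(\cdot,S_z)\ge1/100\}$. Over $Q'_{0.87}$, the set $\Sigma\cap P_{0.88}$ is the graph of a map $\xi$ with $\|\xi\|_{C^{1+\alpha}}\le C\Lambda$.*

*Proof.* By Proposition 3, we may assume that $D(z,r)\le1/N$ for all $z\in\Sigma\cap P_{0.9}$ and $r\le r_0$. Put $d(z)=r_0(0.9-|z|)$. For $\lambda\in(0,1)$ define
$$M=\sup\Big\{d(z)^\kappa\Big(\lambda+\frac r{d(z)}\Big)^{-\alpha}e(z,r):\ z\in\Sigma\cap P_{0.9},\ 0<r\le d(z)\Big\}.$$
This is finite because $\lambda>0$. We claim that $M\le C\Lambda$, with $C$ independent of $\lambda$. Assume $M>0$, choose $(z,r)$ giving at least $M/2$, and write $d=d(z)$.

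If $r\ge d/(4N)$, the claim follows from $e(z,r)\le r^{-\kappa}E(0,1,\mathbf C)$.

If $r<d/(4N)$, put
$$\epsilon=2^{\kappa+1}Md^{-\kappa}(\lambda+r/d)^\alpha\ \ge\ Mr^\alpha .$$
For $z'\in\Sigma\cap P_{Nr}(z)$ and $\varrho\le N$ we have $d(z')\ge d/2\ge\varrho r$. Therefore
$$e(z',\varrho r)\le M(d/2)^{-\kappa}(\lambda+2\varrho r/d)^\alpha\le\epsilon(1+\varrho)^\alpha .$$
On the other hand, $e(z,r)\ge2^{-\kappa-2}\epsilon>c_0\epsilon$. So the forcing hypothesis of Proposition 5 must fail for $\mathcal V^{z,r}$. This means $r^\alpha\|u\|>\epsilon/N$, and hence $M\le N\|u\|$. The claim is proved.

Letting $\lambda\to0$ gives $\bar e(z,r)\le C\Lambda r^\alpha$ for $z\in\Sigma\cap P_{0.88}$ and $r\le r_1$. By (3.2), $\mathbf K_{z,r}$ converges as $r\to0$ to a cone $\mathbf K_z$, with error at most $C\Lambda r^\alpha$. Lemma 4(d) at radius $r_1$ gives $|x|+\mathsf d(\mathbf K_z,\mathbf C)\le C\Lambda$. Lemma 4(a) and Lemma 1 give the excess and perturbation bounds.

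Next apply (3.2), centred at the later of $z$ and $z'$, with $r=2|z-z'|$ and $r'=r/2$. This gives the last bound in (4.4), and also
$$\operatorname{dist}(X'-X,S_z)\le C\Lambda|z-z'|^{1+\alpha}.$$
When $|z-z'|>r_1/2$, both bounds follow instead from the previous paragraph.

The spine $S_z$ is the graph of a linear map $A_z:S\to S^\perp$ with $|A_z|\le C\Lambda$. Thus
$$|x'-x-A_z(y'-y)|\le C\Lambda|z-z'|^{1+\alpha},\qquad|A_z-A_{z'}|\le C\Lambda|z-z'|^\alpha .$$
The first inequality implies $|z-z'|\le2|(y-y',t-t')|$. So $\Sigma$ is a graph with the stated estimate. By Lemma 2, its domain contains $Q'_{0.87}$. ∎

## 5. Proof of Theorem A

### 5.1 Proof of Lemma 6 for $\mathbf Y$

We return to the sequence in Proposition 5. Constants may now depend on a fixed large $R$ and on the test functions. Write $f_i(s,y,t)$ and $v_i(s,y,t)$ for the restrictions to the $i$-th face.

The map $\Pi=\sum_i\pi_i^\perp$ is invertible on $S^\perp$, since its eigenvalues there lie in $\{3/2,3\}$. Put
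$$a=\Pi^{-1}\sum_iv_i,\qquad b_i=v_i-\pi_i^\perp a,\qquad\text{so that }\ \sum_i b_i=0 .$$
We show that $b=(b_i)$ satisfies a Dirichlet condition and $a$ a Neumann condition at $s=0$.

*Step 1: the Dirichlet condition.* Fix $(s,y,t)$ with $0<s<1$. By Lemma 2 and (4.1), there is $X'=x'+y\in\Sigma_t$ with $x'=O(\epsilon)$. Put $X_i=y+sw_i+f_i(s,y,t)$. Lemma 4(b) at $(z',4s)$ and (4.1) give
$$|f_i(s,y,t)-\pi_i^\perp x'|=\operatorname{dist}(X_i-X',\mathbf Y)\le C\epsilon s(1+|\log s|).$$
The linear map $(v_i)\mapsto(b_i)$ vanishes on triples of the form $(\pi_i^\perp x')$. Hence $|b|\le Cs(1+|\log s|)$, and the odd extension of $b$ is caloric.

*Step 2: tilt bounds.* Let $\tau=|T^\perp\pi_S|$, in the Hilbert–Schmidt norm, where $\pi_S$ is the projection onto $S$. Take $X,X',d$ as in Step 1 of Proposition 5. By Lemma 4(b), $T$ is within $C\epsilon$ of the plane of a face of $\mathbf K_{z',4d}$, and $|T^\perp(X-X')|\le C\epsilon d$. With (4.1), we obtain
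$$\tau\le C\epsilon(1+|\log d|),\qquad|T^\perp x|\le|T^\perp(X-X')|+\tau d+|x'|\le C\epsilon .\tag{5.1}$$

Fix a small $\vartheta>0$. By Lemma 4(c), for $X'\in\Sigma_t\cap U_{4R}$ and $r\le1$, the set $\Sigma_t\cap B_r(X')$ lies within $\vartheta r$ of a $(k-1)$-plane. It is therefore covered by $C\vartheta^{1-k}\le\vartheta^{1/2-k}$ balls of radius $\vartheta r$ centred on it. Iterating, we cover $\Sigma_t\cap U_{3R}$ by $C\varrho^{1/2-k}$ balls of any radius $\varrho\le1$. By (A2),
$$\mu_t(U_R\cap\{d\le\varrho\})\le C\varrho^{1/2}.$$
In particular $\mu_t(\Sigma_t\cap U_R)=0$. With (5.1), we conclude that
$$\int_{U_R}\tau^2\,d\mu_t\le C\epsilon^2\qquad\text{for all }t\in(-R^2,0].\tag{5.2}$$

*Step 3: the mean curvature is $O(\epsilon)$ in $L^2$.* Extend $s$ to $\mathbb R^n$ by $s=\max_iX\cdot w_i$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Let $\psi\in C_c^\infty(S\times(-\infty,0))$.

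Functions such as $\chi(s)\psi$ are smooth in a fixed thin neighbourhood of $\mathbf Y$. We cut them off outside that neighbourhood. By (4.2), this changes none of the integrals below.

Put $\phi=\chi(s)^2\psi^2$ and $g=\partial_t(\psi^2)$. For the vector field $Z=\chi(s)^2g\,x$ we have
$$\operatorname{div}_TZ=\chi^2g\,(1+\tau^2)+(\chi^2)'g\;x\cdot T\nabla s-\chi^2\,T^\perp x\cdot T^\perp\nabla g .$$
The second term is supported on the graphs. On the $i$-th graph $\nabla s=w_i$ and $x\cdot Tw_i=s+O(\epsilon^2)$. After an integration by parts in $s$, the integral of this term is $-\int_{\mathbf Y}\chi^2g\,d\mathcal H^k+O(\epsilon^2)$. The term containing $\tau^2$ and the last term have integrals $O(\epsilon^2)$, by (5.1) and (5.2).

On the other hand, $\int\operatorname{div}_TZ\,d\mu_t=-\int\chi^2g\,h\cdot T^\perp x\,d\mu_t$. Since $\phi_t=\chi^2g$, it follows that for a.e. $t$,
$$\Big|\int\phi_t\,d\mu_t-\int_{\mathbf Y}\phi_t\,d\mathcal H^k\Big|\le C\epsilon^2+C\epsilon\int\sqrt\phi\,|h|\,d\mu_t .$$
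Integrate in $t$; the integral over $\mathbf Y$ then vanishes. Writing $H^2=\iint\phi|h|^2d\mu_tdt$, we get $\iint\phi_t\,d\mu_tdt\le C\epsilon^2+C\epsilon H$. Now (A4) and Young's inequality give
$$\tfrac12H^2\le\iint\Big(\phi_t+C|T^\perp\nabla(\chi\psi)|^2+C\phi|u|^2\Big)d\mu_t\,dt\le C\epsilon^2+C\epsilon H .$$
Hence
$$\iint\phi|h|^2\,d\mu_t\,dt\le C\epsilon^2.\tag{5.3}$$

*Step 4: the Neumann condition.* Fix $\sigma<1/2$ and a unit vector $\mathbf a\in S^\perp$. For $Z=\chi(s/\sigma)\psi\,\mathbf a$,
$$\operatorname{div}_TZ=\sigma^{-1}\chi'(s/\sigma)\,\psi\;\mathbf a\cdot T\nabla s-\chi(s/\sigma)\,\mathbf a\cdot T^\perp\nabla\psi .$$
The support of $Z$ has measure at most $C\sigma$. By Cauchy–Schwarz, (5.2) and (5.3), the space-time integrals of the last term and of $h\cdot Z$ are at most $C\sigma^{1/2}\epsilon$ in absolute value. Here $C$ is independent of $\sigma$.

On the $i$-th graph, $Tw_i=w_i+\partial_sf_i+O_\sigma(\epsilon^2)$. The leading terms cancel because $\sum w_i=0$. Dividing by $\epsilon$ and letting $j\to\infty$, we find
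$$\Big|\iiint\sigma^{-1}\chi'(s/\sigma)\,\psi\;\Pi\,\partial_sa\;ds\,dy\,dt\Big|\le C\sigma^{1/2}.\tag{5.4}$$

Let $\tilde a$ be a mollification of $a$ in the variables $(y,t)$. Since $a$ is locally bounded up to $s=0$, so is $\partial_s^2\tilde a=(\partial_t-\Delta_y)\tilde a$. Thus $\tilde a$ is $C^1$ up to $s=0$. Taking $\psi$ to be a translate of the mollifier and letting $\sigma\to0$ in (5.4) gives $\partial_s\tilde a=0$ at $s=0$. So the even extension of $\tilde a$ is caloric, and hence so is that of $a$.

*Step 5: Liouville's theorem.* By (4.3) and $\alpha<1$, the extensions of $a$ and $b$ are affine and independent of $t$. By their parities,
$$a=a_0+Ly,\qquad b_i=sc_i,\qquad c_i\in\mathbf L_i^\perp,\quad\sum_i c_i=0,$$
where $L:S\to S^\perp$ is linear.

Because $\sum c_i=0$, the rule $w_i\mapsto c_i$ defines a linear map on the plane spanned by the $w_i$. Its quadratic form vanishes on three distinct lines, and hence vanishes identically. The map therefore extends to a skew-symmetric map $A$ of $S^\perp$. The Killing field
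$$\Xi(X)=a_0+Ly-L^{\mathsf T}x+Ax$$
satisfies $\pi_i^\perp\Xi(y+sw_i)=v_i(s,y,t)$. ∎

### 5.2 A gluing lemma

**Lemma 8.** *Let $\Omega=\{s>\gamma(y,t)\}$, where $\gamma$ is 1-Lipschitz for the parabolic metric. For $\zeta=(s,y,t)\in\Omega$ put $d(\zeta)=s-\gamma(y,t)$. Let $l\in\{1,2\}$, let $\beta\in(0,1)$, and let $c>0$ be small. Suppose that $[f]_{l+\beta}\le M$ on every cylinder $Q_{cd(\zeta)}(\zeta)$. Then $[f]_{l+\beta}\le C_{c,\beta}M$ on $\overline\Omega$. The statement is local.*

*Proof.* Let $g$ be a derivative of $f$ of parabolic order $l$. Take two points at distance $\varrho$ and raise both by $2\varrho/c$ in the $s$-direction. The raised points lie in one cylinder of the family. Each vertical segment is covered by a chain of cylinders of geometrically increasing size, so the oscillation of $g$ along it is at most $CM\varrho^\beta$. Hence $[g]_\beta\le CM$.

Now let $g$ be a derivative of order $l-1$, and let the two points differ only in time. At the raised points, the values of $g$ differ by at most $M\varrho^{1+\beta}$. The integrals of $\partial_sg$ along the two segments differ by at most $CM\varrho^{1+\beta}$, by the first part. ∎

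### 5.3 End of the proof

It suffices to take any sequence satisfying (1.1) with $\varepsilon\to0$, and to prove the conclusion along a subsequence with a constant independent of the sequence.

*The limit is $\mathbf Y$.* We argue as in [ST1, Proposition 2.5]. For a.e. $t$, the limit given by (F2) is an integral varifold supported in $\mathbf Y$, with $h\in L^2$ normal. Its multiplicity is therefore constant on each face. The three multiplicities are equal, because the first variation has no singular part. So $h=0$, and by (A4) $\mu_t$ is non-increasing in $t$.

The mass bound in (1.1) makes the multiplicity at most $1$ for $t>-9/10$. The support points in (1.1) converge to points of positive density at time $0$. Hence the multiplicity does not vanish before time $0$, and these limit points lie one on each face. Thus $\mathcal V^j\to\mathbf Y$ in $P_{0.94}$, and Proposition 7 applies with $\Lambda=\mathcal E+\|u\|$.

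*The sheets.* Let $z=(\xi(y,t)+y,t)$ and $r\le r_1$. By Proposition 7, on $P_{2/3}\cap\{|x|\ge1/50\}$ the flow $\mathcal V^{z,r}$ consists of three multiplicity-one graphs over the planes $\mathbf L_i$. They differ from the faces of $\mathbf K_z$ by at most $C\Lambda r^\alpha$ in $C^{1+\alpha}$, and those faces have slope at most $C\Lambda$.

Hence the support in $\{0<|x-\xi|<r_1/2\}$ splits into three parts $M_i$, according to which $w_i$ makes a small angle with $x-\xi$. Given $\zeta=(s,y,t)$ with $d=s-\xi\cdot w_i\in(0,r_1/4)$, take $r=4d$. Exactly one point of $M_i$ lies over $\zeta$, and this defines $f_i(\zeta)$. Scaling back gives
$$|f_i|+|\nabla f_i|+[f_i]_{1+\alpha}\le C\Lambda\qquad\text{on }Q_{cd}(\zeta),$$
and $f_i\to\pi_i^\perp\xi$ as $d\to0$.

Lemma 8 gives the estimate up to the junction, and Lemma 1 gives it away from the junction. The graph of $\xi(\cdot,t)$ is $\mu_t$-null by (A2). The tangent half-planes of the sheets at $z$ are the faces of $\mathbf K_z$, so they meet at $120^\circ$. This proves Theorem A, in fact with radius $0.85$ in place of $3/4$. ∎

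## 6. Proof of Theorem B

Choose $p=q$ so that $\alpha=(1+\beta)/2$. Then $1+2\alpha=2+\beta$. Put $\Lambda=\mathcal E+\|u\|_{C^\beta}$. Theorem A applies, and by (F5) each $f_i$ is a classical solution, away from the junction, of
$$\mathcal Lf_i:=\partial_tf_i-g^{ll'}(\nabla f_i)\,\partial_{ll'}f_i=\pi_i^\perp u-\nabla f_i\,(\pi_iu).\tag{6.1}$$
Here $g^{ll'}$ is the inverse of the induced metric. Both $g^{ll'}-\delta^{ll'}$ and the right side have $C^\beta$ norm at most $C\Lambda$. Subtract an affine function from $f_i$ and apply the interior Schauder estimate. With $d=s-\xi\cdot w_i$, this gives
$$|\nabla^2f_i|+|\partial_tf_i|\le C\Lambda\,d^{\alpha-1}.\tag{6.2}$$

### 6.1 Straightening the junction

Extend each $f_i$ across the junction, with $C^{1+\alpha}$ norm at most $C\Lambda$. For small $s\ge0$, define $a(s,y,t)\in S^\perp$ and $b_i(s,y,t)\in\mathbf L_i^\perp$ by
$$\Pi a=\sum_if_i(s+a\cdot w_i,y,t),\qquad b_i=f_i(s+a\cdot w_i,y,t)-\pi_i^\perp a .$$
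The first equation has a unique small solution, by the contraction principle. The function $W=(a,b)$ takes values in a fixed vector space, because $\sum b_i=0$. It satisfies $\|W\|_{C^{1+\alpha}}\le C\Lambda$.

At $s=0$ we have $a=\xi$ and $b=0$. For $s>0$, the height $s+(a-\xi)\cdot w_i$ lies between $s/2$ and $2s$. So $W$ does not depend on the extension, and (6.2) gives $|\nabla^2W|\le C\Lambda s^{\alpha-1}$. The $i$-th sheet is parametrized by
$$X_i=y+sw_i+F_i,\qquad F_i=a+b_i .$$

For any parametrizations of this form, with $F_i\in S^\perp$ and $F_i=\xi$ at $s=0$, the inner unit conormals are
$$w_i+\pi_i^\perp\partial_sF_i-(\nabla\xi)^{\mathsf T}w_i+O(|\nabla F_i|^2).$$
They sum to zero. Therefore
$$\sum_i\pi_i^\perp\partial_sF_i=O\big(\max_i|\nabla F_i|^2\big)\qquad\text{at }s=0,\tag{6.3}$$
and the error is a smooth function of the $\nabla F_i$. For $F_i=a+b_i$, the left side is $\Pi\,\partial_sa$.

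Let $N_i$ be the projection onto $\mathbf L_i^\perp$ along the tangent plane of the $i$-th sheet. Let $g_i$ be the metric induced by $X_i$. The law of motion reads
$$N_i\big(\partial_tF_i-\Delta F_i\big)=N_i\big((g_i^{ll'}-\delta^{ll'})\,\partial_{ll'}F_i+u(X_i,t)\big).$$
When $\nabla W=0$, the map $(a',b')\mapsto(N_i(a'+b_i'))_i$ is the isomorphism $(a',b')\mapsto(\pi_i^\perp a'+b'_i)_i$. It is therefore invertible for small $\nabla W$. We obtain
$$\begin{aligned}&W_t-\Delta W=\mathcal A(\nabla W)\nabla^2W+\sum_i\mathcal B_i(\nabla W)\,u(X_i,t)&&\text{for }s>0,\\&b=0,\qquad\partial_sa=\mathcal G(\nabla W)&&\text{for }s=0.\end{aligned}\tag{6.4}$$
The functions $\mathcal A,\mathcal B_i,\mathcal G$ are smooth, with $\mathcal A(0)=0$, $\mathcal G(0)=0$ and $D\mathcal G(0)=0$.

### 6.2 The $C^{2+\beta}$ estimate

**Lemma 9.** *Let $1/2<\alpha<1$. Let $v$ and $\nabla v$ be continuous on $\overline{Q_1}\cap\{s\ge0\}$, with $v$ of class $C^{2,1}$ for $s>0$. Suppose that, for some constant $c$,*
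$$|v|+|c|\le M,\qquad|v_t-\Delta v-c|\le M|\zeta|^\alpha s^{\alpha-1}.$$
*Suppose also that on $\{s=0\}$ either $v\equiv0$, or $|v_s|\le M|\zeta|^{2\alpha}$ throughout. Then there is a polynomial $\mathsf p$ of parabolic degree at most $2$, with coefficients bounded by $CM$, such that $|v-\mathsf p|\le CM|\zeta|^{1+2\alpha}$.*

*Proof.* Adding $cs^2/2$ to $v$, we may assume $c=0$. For dyadic $r$, let $v_r$ be the caloric function in $Q_r$ whose parabolic boundary values are the odd reflection of $v$ in the Dirichlet case, and the even reflection in the Neumann case. For large $C$, the function
$$\Phi=CMr^{1+2\alpha}\big(2-s/r-(s/r)^{1+\alpha}\big)$$
satisfies $\Phi\ge0$, $-\Phi''>Mr^\alpha s^{\alpha-1}$ and $-\Phi'(0)>Mr^{2\alpha}$. The maximum principle gives $|v-v_r|\le\Phi$ on $Q_r\cap\{s\ge0\}$.

So $v_r-v_{r/2}$ is caloric in $Q_{r/2}$ and bounded by $CMr^{1+2\alpha}$. Its derivatives of parabolic order $l$ are bounded by $CMr^{1+2\alpha-l}$ on $Q_{r/4}$.

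Since $1+2\alpha>2$, the Taylor polynomials $\mathsf p_r$ of $v_r$ at $0$, of parabolic degree $2$, converge to some $\mathsf p$. Moreover $|\mathsf p_r-\mathsf p|\le CMr^{1+2\alpha}$ on $Q_r$.

Since $1+2\alpha<3$, summing over the larger dyadic radii bounds the derivatives of $v_r$ of orders $l=3,4$ by $CMr^{1+2\alpha-l}$ on $Q_{r/4}$. Thus $|v_r-\mathsf p_r|\le CMr^{1+2\alpha}$ there. Combining the three bounds proves the lemma. ∎

Fix a junction point $z_0\in P_{0.8}$. Move it to the origin and rotate by $O(\Lambda)$ so that $\mathbf K_{z_0}=\mathbf Y$. The preceding estimates persist in a neighbourhood of fixed size. In these coordinates $\nabla W(0)=0$, so $|\nabla W|\le C\Lambda|\zeta|^\alpha$. Note also that $|\zeta|^\beta\le|\zeta|^\alpha s^{\alpha-1}$.

By (6.4), Lemma 9 applies to each component of $W$, after a fixed rescaling, with $M=C\Lambda$. So for $t\le t_0$, each $X_i$ agrees with a polynomial map up to an error $C\Lambda|\zeta|^{2+\beta}$.

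Return to the original coordinates. The polynomial map is $C\Lambda$-close to a translate of the inclusion of $\mathbf L_i$. By the inverse function theorem, its image is the graph of a smooth function with $C^4$ norm at most $C\Lambda$. Take the Taylor polynomial of that function. We conclude that each junction point $\zeta_0\in\partial\Omega_i$ has a polynomial $\mathsf p$ of parabolic degree at most $2$, with coefficients bounded by $C\Lambda$, such that
$$|f_i-\mathsf p|\le C\Lambda|\zeta-\zeta_0|^{2+\beta}\qquad\text{on }\Omega_i\cap\{t\le t_0\}.\tag{6.5}$$
Restricting the parametrizations to $s=0$ gives the same statement for $\xi$. By Campanato's characterization, $\|\xi\|_{C^{2+\beta}}\le C\Lambda$.

Let $\zeta$ lie at height $d$ above $\zeta_0$, and put $Q=Q_{2cd}(\zeta)$. By (6.1), the function $\mathcal L(f_i-\mathsf p)$ has $C^\beta$ seminorm at most $C\Lambda$. By (6.5) and comparison with a paraboloid, each of its components has absolute value at most $C\Lambda d^\beta$ somewhere in $Q$. The same bound then holds everywhere in $Q$. The interior Schauder estimate gives
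$$|\nabla^2f_i|+|\partial_tf_i|+[f_i]_{2+\beta}\le C\Lambda\qquad\text{on }Q_{cd}(\zeta).$$
Lemma 8 completes the $C^{2+\beta}$ estimate.

### 6.3 Smoothness

We now have $\|W\|_{C^{2+\beta}}\le C\Lambda$ up to $s=0$. Assume that $u$ is smooth.

Consider the heat equation with a Dirichlet condition on $b$ and a Neumann condition on $a$. Its components decouple, so the classical local $C^{2+\beta}$ estimate holds [LSU, Chapter IV]. By absorption, the estimate survives the following perturbations:

* second-order terms whose coefficients are small in $C^\beta$;
* lower-order terms with $C^\beta$ coefficients;
* first-order terms in the Neumann condition whose coefficients are small in $C^{1+\beta}$.

By (6.4), the difference quotients of $W$ in $y$, and the backward difference quotients in $t$, solve such systems. They are uniformly bounded, so $\nabla_yW$ and $W_t$ are $C^{2+\beta}$.

Suppose inductively that all derivatives of $W$ in $(y,t)$ of order at most $l$ are $C^{2+\beta}$. The difference quotients of those of order $l$ solve systems of the same kind, with interior data bounded in $C^\beta$ and boundary data bounded in $C^{1+\beta}$. Hence all derivatives in $(y,t)$ are $C^{2+\beta}$. Solving (6.4) for $\partial_s^2W$ and differentiating gives the remaining derivatives.

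If $u=0$, the data at each step are smooth functions of previously estimated derivatives, and vanish when those derivatives vanish. So every bound has the form $C_l\mathcal E$.

Finally, $\xi=a|_{s=0}$, and the map $(s,y,t)\mapsto(s+a\cdot w_i,y,t)$ is a smooth diffeomorphism onto $\Omega_i$ near the junction. The regularity of $W$ thus passes to $\xi$ and the $f_i$. Away from the junction we use interior estimates for (6.1). This proves Theorem B. ∎

*Proof of the Corollary.* Condition (A2) holds locally by monotonicity. Let $(X,t)\in\mathcal R$. For a suitable small $r$, the flow $\mathcal V^{(X,t+r^2/4),r}$ satisfies (1.1) after a rotation. Theorem B then gives smoothness in a full neighbourhood of $(X,t)$.

Under the additional assumption, every static tangent flow invariant under a $(k-1)$-dimensional subspace is a multiplicity-one plane or a triple junction. A point with such a tangent flow is regular or lies in $\mathcal R$. By [Wh, §9], the points with no such tangent flow form a set of parabolic dimension at most $k$. ∎

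## 7. Proof of Theorem C

We verify the four cone-dependent statements for $\mathbf C=\mathbf T$. Here $m=k-2$.

**Statement (3.1).** The cross-section is a two-dimensional stationary integral cone in $\mathbb R^3$ of density less than $2$. By [AA], its link is a geodesic net. All densities are below $2$, so the net has multiplicity one and only $120^\circ$ triple vertices. There are ten such nets (see [Ta]). Those of length less than $4\pi$ are the great circle and the links of the triple junction and the tetrahedral cone.

**Lemma 1.** The earlier proof handles the faces, up to time $0$. In a small cylinder centred on an edge of $\mathbf T\setminus S$, the hypotheses (1.1) then hold for large $j$. Theorem A gives the required description and estimate there.

**Lemma 2.** We use the labelling argument of [D] and [CES]. Choose $(y_1,t_1)$ as before. The flow has unit density in the region considered, since $\Theta<2$ there. So we may also require that $2\mu_{t_1}=\sum_a\mathcal H^k\llcorner\partial^*\mathcal O_a(t_1)$ in that region.

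By (F4), (3.1), (F5) and Theorem A, for a small ball $B\ni y_1$ the set $\operatorname{spt}\mu_{t_1}\cap\{|x|\le\sigma,\ y\in B\}$ has only regular points and $C^1$ triple junctions. Each complementary component lies in one phase, up to a null set. The two sides of a sheet lie in different phases.

The four chambers at $|x|=\sigma$ are pairwise adjacent, so they carry four distinct phases, say $1,2,3,4$. Along the triple junctions, the set of three adjacent phases is locally constant. Hence the junction points with phases $\{1,2,3\}$ form an $(m+1)$-manifold that projects properly to $B$. Its boundary is a single graph over $B$. This gives the same contradiction mod $2$.

**Lemma 6.** Near an edge of $\mathbf T\setminus S$, the functions $\xi/\epsilon$ and $f_i/\epsilon$ from Theorem A are bounded in $C^{1+\alpha}$. So $v$ is $C^{1+\alpha}$ up to the edges, away from $S$. Pass to the limit in the identity $f_i=\pi_i^\perp\xi$ on the junction, and in (6.3) with $F_i=(\xi\cdot w_i)w_i+f_i(s+\xi\cdot w_i,\cdot,\cdot)$. At each edge point we obtain
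$$v_i=\pi_i^\perp c\ \text{ for some vector }c,\qquad\sum_i\partial_sv_i=0 .\tag{7.1}$$

The link $\Gamma\subset\mathbb S^2$ consists of six arcs of length $\ell$. On an arc with unit tangent $\mathbf e$, write a normal field at the point $\omega$ as $g\,\omega\times\mathbf e$. If the three arcs at a vertex are oriented away from it, (7.1) becomes
$$g_1+g_2+g_3=0,\qquad g_1'=g_2'=g_3' .$$
With these conditions, $-g''$ is a nonnegative self-adjoint operator with compact resolvent. We determine its eigenvalues $\lambda^2$ with $\lambda<\pi/\ell$.

If $\lambda=0$, then $g$ is constant on each arc and defines a cycle of the graph $\Gamma$. This space has dimension $6-4+1=3$, so it consists of the normal parts of translations.

If $0<\lambda<\pi/\ell$, put $G=g'$. This function does not depend on the orientations and is continuous on $\Gamma$. It solves $G''=-\lambda^2G$, and its outgoing derivatives sum to zero at each vertex. It is determined by its four vertex values $G_a$, which satisfy
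$$\sum_{a'\ne a}G_{a'}=3\cos(\lambda\ell)\,G_a .$$
The adjacency matrix of the complete graph on four vertices has eigenvalues $3,-1,-1,-1$. So $\cos\lambda\ell=-1/3$, that is, $\lambda=1$. This eigenspace has dimension at most $3$, so it consists of the normal parts of rotations.

Expand $v$ in eigenfunctions, and let $r=|x|$. By (7.1), the boundary terms vanish when we integrate by parts on $\Gamma$. So the coefficient $\hat v(r,y,t)$ of an eigenfunction with eigenvalue $\lambda^2$ solves
$$\mathcal L_\lambda\hat v:=\big(\partial_t-\partial_r^2-r^{-1}\partial_r-\Delta_y+\lambda^2r^{-2}\big)\hat v=0\qquad\text{for }r>0,$$
and it obeys the bound (4.3).

*The cases $\lambda=0,1$.* Use polar coordinates $(r,\varphi)$ on $\mathbb R^2$. The function $\hat v\cos\lambda\varphi$ is caloric on $(\mathbb R^2\setminus\{0\})\times S\times(-\infty,0)$. It is locally bounded, so the codimension-two singularity is removable. By (4.3) it is affine and independent of $t$. Thus $\hat v$ is an affine function of $y$ if $\lambda=0$, and a multiple of $r$ if $\lambda=1$.

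*The case $\lambda\ge\pi/\ell$.* Choose $\gamma\in(1+\alpha,\pi/\ell)$, so that $\gamma<2$. For small $c>0$, the function
$$\Phi=r^\gamma+c\,(r^2+|y|^2-t)^{\gamma/2}+r^{-\lambda}$$
satisfies $\mathcal L_\lambda\Phi\ge(\lambda^2-\gamma^2-Cc)\,r^{\gamma-2}>0$. For each $\delta>0$, the bound (4.3) gives $|\hat v|\le\delta\Phi$ outside a compact subset of $\{r>0,\ t\le0\}$. By the maximum principle, this holds everywhere. Hence $\hat v=0$.

So $v$ is the normal part of $a_0+Ly+Ax$, with $A$ skew-symmetric. Subtracting the tangential field $L^{\mathsf T}x$ makes this a Killing field. This proves Lemma 6.

**Conclusion.** Proposition 7 now applies to every sequence of multiphase flows with $D(\mathcal V^j,\mathbf T)\to0$. It gives assertion 1 and the estimates in assertion 2. Its perturbation statement, together with Lemma 1 away from $S$, gives assertion 3.

By (4.4), any tangent flow at $z$ is supported in $\mathbf K_z$ for negative times. Its multiplicity is constant on each face, and equals $1$ by the perturbation statement. This proves uniqueness and completes the proof of Theorem C. ∎
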